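\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\pt}{\mathrm{pt}}

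\title{Counting Rational Curves on Fano Manifolds of Large Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14N35, 14M10, 11B65}
\keywords{Fano manifolds, quantum periods, weighted complete intersections, quasi-maps, supercongruences}

\begin{document}
\begin{abstract}
We prove that the quantum period of a Fano manifold of dimension $n$ and index at least $\frac34(n+1)$ is given by the factorial formula known for weighted complete intersections. This yields exact counts of lines, with no assumption on the fundamental linear system. The bound on the index is sharp. The proof studies the Hilbert series of a cone of rational curves at roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{index} of a Fano manifold $X$ of dimension $n$ is the largest integer $r$ such that $-K_X=rL$ for a line bundle $L$. Its \emph{coindex} is $c=n+1-r$. Kobayashi and Ochiai, Fujita, and Mukai classified the cases $c\le3$ \cite{KO73,Fujita90,Mukai89}. In their lists, every manifold of sufficiently large dimension is a weighted complete intersection. There is no classification for $c\ge4$, where even the existence of sections of $L$ is a delicate matter; see \cite{Ambro99,HS19}.

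One expects a Fano manifold to be a weighted complete intersection whenever $c$ is small compared with $n$. For very ample $L$, this expectation is closely related to Hartshorne's conjecture \cite{Hartshorne74}, and it was studied by Ionescu and Russo \cite{IR13}. We consider its enumerative form. Write $\langle\cdots\rangle_d$ for the genus-zero Gromov--Witten invariants of $L$-degree $d$, and put
\[
a_0=1,\qquad a_d=\langle\psi^{rd-2}[\pt]\rangle_d\quad(d\ge1).
\]
The series $\sum a_dt^{rd}$ is the \emph{quantum period} of $X$. It is the invariant on which the classification of Fano manifolds by mirror symmetry is based \cite{Golyshev07,CCGK16}.

Let $X\subset\Pp(w_0,\dots,w_{n+k})$ be a smooth well-formed complete intersection of degrees $\delta_1,\dots,\delta_k$, with $n\ge3$ and $r\ge2$. Then
\begin{equation}\label{eq:data}
\sum_iw_i-\sum_j\delta_j=r,\qquad
\#\{i:m\mid w_i\}\le\#\{j:m\mid\delta_j\}\quad\text{for all }m\ge2;
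\end{equation}
see \cite{PST17}. By the work of Givental and Przyjalkowski \cite{Givental96,Prz07},
\begin{equation}\label{eq:period}
a_d=\frac{(\delta_1d)!\cdots(\delta_kd)!}{(w_0d)!\cdots(w_{n+k}d)!}\qquad(d\ge0).
\end{equation}

\begin{question}\label{q:main}
Do \eqref{eq:data} and \eqref{eq:period} hold, for suitable integers $\delta_j$ and $w_i$, on every Fano manifold whose index is large compared with its dimension?
\end{question}

We answer this question. For a positive integer $w$, put
\[
E_w(x,y)=w\prod_{a=1}^{w-1}\bigl(ax+(w-a)y\bigr).
\]

\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold of dimension $n$ and index $r\ge\frac34(n+1)$. Then there are positive integers $\delta_1,\dots,\delta_k$ and $w_0,\dots,w_{n+k}$ satisfying \eqref{eq:data} and \eqref{eq:period}. Moreover,
\begin{equation}\label{eq:lines}
\frac1{(L^n)}\sum_{i=0}^c\langle L^{n-i},L^{n-c+i}\rangle_1\,x^iy^{c-i}
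=\frac{\prod_jE_{\delta_j}(x,y)}{\prod_iE_{w_i}(x,y)}.
\end{equation}
\end{theorem}

A \emph{line} is a rational curve of $L$-degree one. By \cite{Kebekus02,HM04}, the number $a_1$ is the total degree of the varieties of tangent directions to lines at a general point. For each $c$, the theorem leaves finitely many values for this degree, independent of $n$. They are $4,6,12,60$ for $c=2$, and $8,12,24,120$ for $c=3$. The Grassmannian $\mathrm{Gr}(2,5)$ and the spinor tenfold both satisfy $4r=3n+2$, and they have $(c,a_1)=(2,3)$ and $(3,5)$, respectively. Hence the hypothesis $4r\ge3n+3$ cannot be replaced by $4r\ge3n+2$.

We also obtain Conjecture~$\mathcal O$ of Galkin, Golyshev and Iritani \cite{GGI16} and Galkin's lower bound conjecture \cite{Galkin14} in this range, with an exact value for the spectral radius.

\begin{corollary}\label{cor:spectrum}
In the situation of Theorem~\ref{thm:main}, the nonzero eigenvalues of quantum multiplication by $c_1(X)$ are simple. They are the products of the $r$-th roots of unity with
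\[
T=r\Bigl(\prod_j\delta_j^{\delta_j}\Big/\prod_iw_i^{w_i}\Bigr)^{1/r}.
\]
We have $T\ge n+1$, with equality only for $\Pp^n$.
\end{corollary}

These statements are enumerative. We do not prove that $X$ is a weighted complete intersection, and \eqref{eq:data} alone does not ensure that a smooth one with these data exists.

We work over $\C$, and cohomology has rational coefficients. The hypothesis of Theorem~\ref{thm:main} is equivalent to $r\ge3c$. If $c\le1$, then $X$ is a projective space or a quadric \cite{KO73}, and both results follow from \cite{Givental96}. From now on we assume
\begin{equation}\label{eq:standing}
c\ge2,\qquad r\ge3c.
\end{equation}
Then $2r-n=r-c+1>2c\ge4$. In particular, $\Pic(X)=\Z L$ by Wi\'sniewski's theorem \cite{Wis90}.

The proof begins with a Barth-type statement for $X$, which makes $a_d$ a hypergeometric sequence. We then identify $a_d$ with the volume of an affine cone $Q_d$ of rational curves through a very general point. The locus in $Q_d$ fixed by a root of unity consists of multiple covers. Two terms of the Hilbert series at that root give congruences for the integers $d!^ra_d$. The congruences modulo $p$ determine the hypergeometric parameters, and those modulo $p^{2k}$ determine the remaining scale factor.

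\begin{remark}
Bai, Pomerleano and Seidel conjecture a Frobenius structure on the quantum connection of every Fano manifold, and prove it for toric manifolds and Grassmannians \cite{BPS25}. Our congruences belong to the same circle of ideas, but do not use that conjecture. Kartik and Smirnov derive Dwork congruences for certain vertex functions from a $q$-deformation \cite{KS25}. The passage from derivatives at roots of unity to supercongruences is familiar for $q$-binomial coefficients \cite{Andrews99,Gorodetsky19}. The $p$-adic analysis of hypergeometric coefficients goes back to Dwork and Christol; see \cite{Christol86}. The use of the hard Lefschetz theorem in Section~\ref{sec:lines} is modelled on Hartshorne's proof of Barth's theorem \cite{Hartshorne74}.
\end{remark}

\section{Chains of two lines}\label{sec:lines}

We use the theory of rational curves in \cite[Chapter~II]{Kollar96}. By Mori's theorem, every point of $X$ lies on a rational curve of anticanonical degree at most $n+1$. Since $n+1<2r$, this curve is a line. Lines cannot break, so their parameter space is proper, and only finitely many lines contain two given distinct points.

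Fix a covering component $H$ of the normalized space of lines, with universal $\Pp^1$-bundle $U\to H$ and evaluation map $e:U\to X$. Then $\dim U=n+r-2$. For $x\in X$, every irreducible component of $e^{-1}(x)$ has dimension at least $r-2$. Its lines sweep out an irreducible subvariety of codimension at most $c$, which we call a \emph{cone with vertex $x$}.

\begin{lemma}\label{lem:meet}
Let $A,B\subset X$ be irreducible closed subvarieties with $\codim A+\codim B<r$. If some line meets both of them, then $A\cap B\ne\emptyset$.
\end{lemma}
\begin{proof}
Suppose that $A\cap B=\emptyset$. A line meeting both is then contained in neither. Parametrize the given line by $f:\Pp^1\to X$ so that $f(0)\in A$, $f(\infty)\in B$ and $x=f(1)\notin A\cup B$.

The scheme $\Hom(\Pp^1,X)$ has dimension at least $n+r$ at $f$. Since $X^3$ is smooth, the locus of maps sending $(0,1,\infty)$ into $A\times\{x\}\times B$ has dimension at least $r-\codim A-\codim B\ge1$ at $f$. Each line has only finitely many such parametrizations. A curve in this locus therefore gives a nonconstant family of lines.

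Complete this family to a ruled surface with a generically finite morphism to $X$. The points $0,1,\infty$ give three sections, which map into $A$, $\{x\}$ and $B$. They are pairwise disjoint, so each has self-intersection zero. The second section is contracted, so it has negative self-intersection. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:two}
Let $A$ be a cone with general vertex $z$. Then every point of $X$ lies on a line of $H$ that meets $A$.
\end{lemma}
\begin{proof}
The tangent vectors to the lines of $H$ span a distribution $D$ on a dense open subset of $X$. We recall why $D$ is bracket-generating; compare \cite[Proposition~13]{HM98}. Let $\mathcal F$ be the foliation generated by $D$. A general line is tangent to $\mathcal F$ and avoids its singular set, which has codimension at least two. By the Bott connection, $\det N_{\mathcal F}$ has degree zero on this line. It is therefore trivial, so $\mathcal F$ is defined by a global holomorphic form. As $X$ is Fano, this forces $\mathcal F=T_X$. Since $z$ is general, the iterated brackets of $D$ span $T_X$ near $z$.

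Put $A_1=A$. Suppose that an irreducible subvariety $A_i\ni z$ has been constructed and that $A_i\ne X$. Then $D$ is not tangent to $A_i$. Hence some component of $e^{-1}(A_i)$ dominates $A_i$ and has a line not contained in $A_i$. Let $A_{i+1}\supsetneq A_i$ be the union of the lines of this component. It is closed and irreducible, and each of its points lies on a line meeting $A_i$. After finitely many steps we reach $A_m=X$.

Let $x\in X$, and let $B$ be a cone with vertex $x$. Certainly $B$ meets $A_m$. If $B$ meets $A_{i+1}$, then some line meets both $B$ and $A_i$. Their codimensions have sum at most $2c<r$, so $B$ meets $A_i$ by Lemma~\ref{lem:meet}. By descending induction, $B$ meets $A$.
\end{proof}

\begin{proposition}\label{prop:barth}
For $0<i<2r-n$, we have $H^i(X)=L\cdot H^{i-2}(X)$. In particular, the cohomology of $X$ in degrees at most $2c$ is spanned by powers of $L$.
\end{proposition}
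\begin{proof}
Fix $\alpha\in H^i(X)$. Let $S$ be the $\Pp^1$-bundle formed by the lines of the cone $A$ in Lemma~\ref{lem:two}. By the Leray--Hirsch theorem, $\alpha|_S=b_0+Lb_1$, where $b_0$ and $b_1$ come from the base. Restriction to the section contracted to $z$ gives $b_0=0$.

By Lemma~\ref{lem:two}, we can choose a component $Z_0$ of $S\times_XU$ such that evaluation on the last factor of $Z=Z_0\times_HU$ is a surjection $g:Z\to X$. Thus $Z$ parametrizes chains of two lines starting at $z$, and $g$ records the endpoint. Let $y:Z\to A$ record the point where the lines are joined, and put $\eta=y^*L$. We have $\dim Z\ge2r-2$.

The $\Pp^1$-bundle $Z\to Z_0$ has a section on which $g=y$. Write $g^*\alpha=b_0'+g^*L\cdot b_1'$ with $b_0',b_1'\in H^*(Z_0)$. Restriction to this section gives $\eta b_1=b_0'+\eta b_1'$. Hence
\begin{equation}\label{eq:relation}
g^*\alpha=\eta\,\beta+g^*L\cdot\beta'
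\end{equation}
for some classes $\beta,\beta'$ of degree $i-2$.

The lines through $z$ do not cover $X$. So at a general point of $Z$, the point $y$ differs from both $z$ and $g$. It follows that $(g,y):Z\to X\times X$ is generically finite onto its image $Z'$. Put $s=\dim Z'-n\ge2r-n-2$. The decomposition theorem \cite{BBD82}, applied to a resolution of $Z$, gives an $H^*(Z')$-linear map $H^*(Z)\to IH^*(Z')$ sending $1$ to $1$. Thus \eqref{eq:relation} holds in $IH^*(Z')$. On $Z'$, the class $\eta$ is ample relative to $g$.

Let $K=Rg_*IC_{Z'}$, so that $IH^j(Z')=\mathbb H^{j-n-s}(X,K)$. Consider the morphism
\[
(1,\eta):\ \Q_X[n+s]\oplus({}^p\tau_{<0}K)[-2]\longrightarrow K.
\]
By the relative hard Lefschetz theorem, $\eta:{}^pH^l(K)\to{}^pH^{l+2}(K)$ is injective for $l<0$. The unit embeds the simple perverse sheaf $\Q_X[n]$ in ${}^pH^{-s}(K)$, whereas ${}^pH^{-s-2}(K)$ has proper support. Hence $(1,\eta)$ is injective on perverse cohomology. Its source and target are sums of shifted semisimple perverse sheaves, so it has a left inverse.

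The first component of a left inverse induces an $H^*(X)$-linear map $\tau:IH^*(Z')\to H^*(X)$ with $\tau(1)=1$. It kills $\eta\beta$ whenever $\beta$ comes from ${}^p\tau_{<0}K$. A perverse sheaf on $X$ has no hypercohomology in degrees below $-n$. Therefore every class of degree less than $s$ comes from ${}^p\tau_{<0}K$. Since $i-2<s$, applying $\tau$ to \eqref{eq:relation} gives $\alpha=L\cdot\tau(\beta')$.
\end{proof}

\section{The quantum recursion}\label{sec:recursion}

Denote the left-hand side of \eqref{eq:lines} by
\[
F(x,y)=\sum_{i=0}^c\lambda_ix^iy^{c-i},
\]
and put $P(x)=F(x,x-1)\in\Q[x]$. Since $F$ is symmetric and homogeneous,
\begin{equation}\label{eq:symmetry}
P(1-x)=(-1)^cP(x).
\end{equation}

Because $2r>n+1$, only curves of degree at most one contribute to small quantum multiplication by $L$. With the quantum parameter equal to one, we have
\[
L*\alpha=L\alpha+\Lambda\alpha,\qquad\int_X\Lambda\alpha\cdot\beta=\langle\alpha,\beta\rangle_1.
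\]
The operator $\Lambda$ is self-adjoint and lowers degrees by $2r-2$. Its image therefore lies in degrees at most $2c$, and Proposition~\ref{prop:barth} gives
\begin{equation}\label{eq:Lambda}
\Lambda(L^j)=0\quad(j<r-1),\qquad\Lambda(L^{n-i})=\lambda_iL^{c-i}\quad(0\le i\le c).
\end{equation}

\begin{proposition}\label{prop:recursion}
For every $d\ge1$, we have $d^{n+1}a_d=P(d)\,a_{d-1}$.
\end{proposition}
\begin{proof}
Put $I_0(\alpha)=\int_X[\pt]\,\alpha$, and $I_d(\alpha)=\sum_{l\ge0}\langle\psi^l[\pt],\alpha\rangle_d$ for $d\ge1$. The string equation gives $I_d(1)=a_d$. The divisor equation and the topological recursion relation \cite[Chapter~10]{CK99} give
\[
I_d(L\alpha)=d\,I_d(\alpha)-I_{d-1}(\Lambda\alpha)\qquad(d\ge1).
\]
By \eqref{eq:Lambda}, it follows that $I_d(L^j)=d^ja_d$ for $j\le r-1$ and $d\ge0$. Continuing the recursion up to $L^{n+1}=0$, we find
\[
0=d^{n+1}a_d-\sum_{i=0}^cd^i\lambda_iI_{d-1}(L^{c-i})
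=d^{n+1}a_d-F(d,d-1)\,a_{d-1}.\qedhere
\]
\end{proof}

\section{The cone of based curves}\label{sec:cone}

\subsection{Strata and fixed loci}
Let $R=\bigoplus_{m\ge0}H^0(X,L^m)$ and $\widehat X=\Spec R$. The complement of the vertex in $\widehat X$ is a $\Gm$-torsor over $X$. Choose a very general point $z\in X$, so that all rational curves through $z$ are free \cite[II.3.11]{Kollar96}. Fix a lift $\hat z\in\widehat X$.

Let $Q_d$ be the reduced affine scheme of morphisms $\phi:\Aa^1\to\widehat X$ such that
\[
\phi(0)=\hat z,\qquad\deg(s\circ\phi)\le md\quad\text{for all }s\in R_m.
\]
Rescaling the coordinate $u$ of $\Aa^1$ defines a $\Gm$-action on $Q_d$. The coefficient of $u^j$ in $s\circ\phi$ has weight $j$. Thus $\C[Q_d]$ is positively graded, and the constant map is the only fixed point.

Let $M_d$ be the scheme of morphisms $f:\Pp^1\to X$ of degree $d$ with $f(0)=z$. It is nonempty because it contains covers of a line. It is smooth of pure dimension $rd$ because its members are free.

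\begin{lemma}\label{lem:strata}
The scheme $M_d$ is open in $Q_d$, and its complement has dimension at most $rd-r+1$. For $m\ge1$, the substitution $u\mapsto u^m$ identifies $Q_{\lfloor d/m\rfloor}$ with the locus in $Q_d$ fixed by the $m$-th roots of unity. If $m\mid d$, this locus meets $M_d$ in $M_{d/m}$.
\end{lemma}
\begin{proof}
A morphism $\phi:\Aa^1\to\widehat X$ with $\phi(0)=\hat z$ induces a map $f\in M_b$ for some $b\ge0$. An isomorphism $f^*L\simeq\OO(b\cdot\infty)$ gives a lift $\phi_f$ of $f|_{\Aa^1}$ that avoids the vertex. We normalize it by $\phi_f(0)=\hat z$. Then $\phi=h\cdot\phi_f$ for a rational function $h$ with $h(0)=1$. Since a power of $L$ is globally generated, $h$ is a polynomial, and
\begin{equation}\label{eq:degree}
\max_{l>0,\ s\in R_l}\frac{\deg(s\circ\phi)}l=b+\deg h.
\end{equation}
Hence $Q_d$ is the disjoint union of the images of $M_b\times\Aa^{d-b}$ for $0\le b\le d$. The stratum $b=d$ is the open set where $\phi$ and its degree-$d$ leading coefficient both avoid the vertex, and it is isomorphic to $M_d$. This proves the first assertion.

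A map is fixed by the $m$-th roots of unity exactly when it has the form $\phi(u)=\phi'(u^m)$. The number \eqref{eq:degree} for $\phi$ is $m$ times the corresponding number for $\phi'$. The latter is an integer, so $\phi\in Q_d$ if and only if $\phi'\in Q_{\lfloor d/m\rfloor}$. The degree $b$ is also multiplied by $m$, which gives the last assertion.
\end{proof}

\subsection{The volume and the Hilbert series}
We normalize the equivariant parameter $\hbar$ so that the divisor of a function of weight $j$ has class $j\hbar$. Let $V$ be the spectrum of a finitely generated positively graded $\C$-algebra, with fixed point $o$. By localization, an equivariant Borel--Moore class $\gamma$ of degree $2i$ on $V$ satisfies
\[
\gamma=\vol(\gamma)\,\hbar^{-i}[o]
\]
after inverting $\hbar$, for a unique rational number $\vol(\gamma)$. In particular, $\vol(\hbar\gamma)=\vol(\gamma)$.

For a finitely generated graded module $\mathcal M$ with Hilbert series $H_{\mathcal M}(q)$, the equivariant Riemann--Roch theorem \cite{EG00} reads
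\begin{equation}\label{eq:RR}
H_{\mathcal M}(e^{-x})=\sum_i\vol\bigl(\tau_i(\mathcal M)\bigr)\,x^{-i}.
\end{equation}
Here $\tau_i$ is the $i$-dimensional part of the Riemann--Roch transformation. On a smooth open set, this transformation is the product of the Chern character and the Todd class.

Write $H_d(q)$ for the Hilbert series of $\C[Q_d]$, and $[Q_d]$ for the class of the closure of $M_d$.

\begin{lemma}\label{lem:volume}
We have $a_d=\vol[Q_d]=\lim_{q\to1}(1-q)^{rd}H_d(q)>0$.
\end{lemma}
\begin{proof}
The second equality follows from \eqref{eq:RR}, and the limit is positive because $\dim Q_d=rd$. For the first equality, let $d\ge1$. Let $G$ be the stack of genus-zero stable maps to $X\times\Pp^1$ of bidegree $(d,1)$ that have no vertical component over $0$ and pass through $(z,0)$. It has an equivariant virtual class of dimension $rd$. On the open subset $M_d$, this is the fundamental class.

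Choose $m$ with $L^m$ very ample, and a basis of $R_m$. Let $\Aa$ be the affine space of tuples of polynomials of degree at most $md$ whose value at $0$ is given by $\hat z$. Givental's contraction \cite{Givental96} is a proper equivariant morphism $G\to\Aa$. The natural morphism $Q_d\to\Aa$ is finite. The two morphisms restrict to the same embedding of $M_d$. Both send the complement of $M_d$ into the image of $Q_d\setminus M_d$, which has dimension less than $rd$. Hence $[G]^{\mathrm{vir}}$ and $[Q_d]$ have the same image in $\Aa$.

The fixed locus of $G$ consists of a constant section with a stable map of degree $d$ attached over $\infty$. It is the fibre of $\overline M_{0,1}(X,d)$ over $z$, and its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. Virtual localization \cite{GP99} gives
\[
\vol[Q_d]\,\hbar^{-rd}=\Bigl\langle\frac{[\pt]}{\hbar(\hbar-\psi)}\Bigr\rangle_d=a_d\,\hbar^{-rd}.\qedhere
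\]
\end{proof}

Put
\[
N_d(q)=H_d(q)\prod_{j=1}^d(1-q^j)^r,\qquad A_d=d!^r\,a_d.
\]

\begin{lemma}\label{lem:polynomial}
The function $N_d(q)$ is a polynomial with integer coefficients, and $N_d(1)=A_d$. In particular, $A_d$ is a positive integer.
\end{lemma}
\begin{proof}
All poles of $H_d$ in $\C$ are roots of unity. Let $\zeta$ have order $m$. If $\xi\in\C[Q_d]$ has weight $j$ with $m\nmid j$, then
\[
(1-q^j)H_{\mathcal M}=H_{\mathcal M/\xi\mathcal M}-q^jH_{\ker(\xi|_{\mathcal M})},
\]
and $1-q^j$ does not vanish at $\zeta$. Apply this identity successively to all generators whose weight is not divisible by $m$. It expresses $H_d$ through Hilbert series of modules supported on the fixed locus of $\zeta$, with coefficients regular at $\zeta$.

By Lemma~\ref{lem:strata}, the pole of $H_d$ at $\zeta$ therefore has order at most $r\lfloor d/m\rfloor$. This is the order of vanishing of $\prod_j(1-q^j)^r$ at $\zeta$. Hence $N_d$ is a polynomial, and its Taylor coefficients are integers. Its value at $1$ is given by Lemma~\ref{lem:volume}.
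\end{proof}

\section{Multiple covers and congruences}\label{sec:roots}

By Proposition~\ref{prop:barth}, we have $\ch_2(T_X)=\sigma L^2$ for some $\sigma\in\Q$. Put $\kappa=(r-2\sigma)/4$. Let $\chi$ be the character of $\Gm$ with first Chern class $\hbar$.

\begin{lemma}\label{lem:c1}
In the equivariant cohomology of $M_d$,
\[
\hbar\,c_1(T_{M_d})=\bigl(\sigma d^2+\tfrac12rd\bigr)\hbar^2.
\]
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the bundle on $M_d$ with fibre $H^0(\Pp^1,f^*T_X)$. The evaluations of $\mathcal V$ at $0$ and at $\infty$ are surjective. The kernel of the first is $T_{M_d}$. Multiplication by $u$ identifies the kernel of the second with $T_{M_d}\otimes\chi^{-1}$. Hence, in equivariant $K$-theory,
\[
(1-\chi^{-1})\,T_{M_d}=\mathrm{ev}_\infty^*T_X-n.
\]
The leading coefficient of $\phi_f$ trivializes $\mathrm{ev}_\infty^*L$, and turns an element of $R_m$ into a function of weight $md$. Therefore $\mathrm{ev}_\infty^*c_1(L)=d\hbar$. Taking $\ch_2$ in the displayed identity gives
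\[
\hbar\,c_1(T_{M_d})-\tfrac12rd\,\hbar^2=\sigma d^2\hbar^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:expansion}
Let $d\ge1$, and let $\zeta$ be a root of unity whose order $m\ge1$ divides $d$. Then
\[
N_d(\zeta)=A_{d/m},\qquad\zeta N_d'(\zeta)=\kappa d^2A_{d/m}.
\]
\end{proposition}
\begin{proof}
Let $Y\simeq Q_{d/m}$ be the fixed locus of $\zeta$. Put $Y^\circ=Y\cap M_d$ and $k=\dim Y=rd/m$. The complement of $Y^\circ$ has dimension at most $k-5$. Hence equivariant homology classes on $Y$ of complex dimension at least $k-2$ are determined by their restrictions to $Y^\circ$. The weights on $Y$ are $m$ times those on $Q_{d/m}$, so
\[
\vol[Y]=m^{-k}a_{d/m}.
\]

Let $\pi(u)=u^m$. The decomposition $\pi_*\OO(-0)=\bigoplus_{j=1}^mu^j\OO(-\infty)$ gives, at a point $f=f'\circ\pi$ of $Y^\circ$,
\[
H^0\bigl(f^*T_X(-0)\bigr)=\bigoplus_{j=1}^mu^jH^0\bigl(f'^*T_X(-\infty)\bigr).
\]
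Thus the eigenbundles $T_1,\dots,T_m$ of $T_{M_d}|_{Y^\circ}$ satisfy
\begin{equation}\label{eq:eigen}
T_m=T_{Y^\circ},\qquad T_j\simeq T_m\otimes\chi^{j-m}.
\end{equation}

By the localization theorem in equivariant $K$-theory \cite{Thomason92}, the class of $\OO_{Q_d}$ comes from $Y$ after localizing at $q=\zeta$. The resulting class restricts on $Y^\circ$ to $\prod_{j<m}\lambda_{-1}(T_j^*)^{-1}$. Split sheaves on $Y$ according to their weights modulo $m$, and apply \eqref{eq:RR} to each summand. The first two Laurent coefficients of $H_d(\zeta e^{-x})$ are then the volumes of the first two terms of
\[
\operatorname{td}(T_m)\prod_{j=1}^{m-1}\prod_\nu\bigl(1-\zeta^je^{-\nu}\bigr)^{-1}\cap[Y^\circ],
\]
where $\nu$ runs over the Chern roots of $T_j$. Since $\prod_{j=1}^{m-1}(1-\zeta^j)=m$, these two terms are
\[
m^{-k}\Bigl(1+\tfrac12c_1(T_{M_d})-\sum_{j=1}^{m-1}\theta_j\,c_1(T_j)\Bigr)\cap[Y^\circ],
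\qquad\theta_j=\frac{1+\zeta^j}{2(1-\zeta^j)}.
\]

We have $\theta_{m-j}=-\theta_j$, so $\sum_j\theta_j=0$. By \eqref{eq:eigen}, it follows that $\sum_j\theta_jc_1(T_j)=k\theta\hbar$, where $\theta=\sum_jj\theta_j$ depends only on $\zeta$. To compute the volume of $c_1(T_{M_d})\cap[Y^\circ]$, multiply it by $\hbar$ and use Lemma~\ref{lem:c1}. We obtain
\begin{equation}\label{eq:twoterms}
H_d(\zeta e^{-x})=\frac{a_{d/m}}{(m^2x)^k}
\Bigl(1+\bigl(\tfrac12\sigma d^2+\tfrac14rd-k\theta\bigr)x+O(x^2)\Bigr).
\end{equation}

The same computation applies to the affine space with $r$ coordinates of each weight $1,\dots,d$. Its eigenbundles also satisfy \eqref{eq:eigen}, and its first Chern class is $\frac12rd(d+1)\hbar$. Hence
\[
\prod_{j=1}^d(1-\zeta^je^{-jx})^{-r}=\frac{(d/m)!^{-r}}{(m^2x)^k}
\Bigl(1+\bigl(\tfrac14rd(d+1)-k\theta\bigr)x+O(x^2)\Bigr).
\]
Dividing \eqref{eq:twoterms} by this identity gives
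$N_d(\zeta e^{-x})=A_{d/m}\bigl(1-\kappa d^2x+O(x^2)\bigr)$, as required.
\end{proof}

\begin{corollary}\label{cor:congruence}
Let $p$ be a prime.
\begin{enumerate}
\item For every $d\ge1$, we have $A_{pd}\equiv A_d\pmod p$.
\item If $\kappa\in\Z_{(p)}$, then $A_{p^k}\equiv A_{p^{k-1}}\pmod{p^{2k}}$ for every $k\ge1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The integer polynomial $N_{pd}(q)-A_d$ vanishes at the primitive $p$-th roots of unity. It is therefore divisible by $1+q+\dots+q^{p-1}$. Setting $q=1$ proves (1).

For (2), put $d=p^k$ and
\[
S(q)=\frac{q^d-1}{q-1},\qquad D(q)=N_d(q)-N_{d/p}(q^p).
\]
Let $\zeta$ be a root of $S$, of order $m$. Then $\zeta^p$ has order $m/p$, and Proposition~\ref{prop:expansion} gives
\[
D(\zeta)=0,\qquad\zeta D'(\zeta)=\kappa\,(d^2-d^2/p)\,N_d(\zeta).
\]
Thus $D=SE$ with $E\in\Z[q]$. Since $\zeta S'(\zeta)=d/(\zeta-1)$, the polynomial
\[
E(q)-\kappa\,(d-d/p)(q-1)N_d(q)\in\Z_{(p)}[q]
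\]
vanishes at every root of $S$. As $S$ is monic with simple roots, it divides this polynomial in $\Z_{(p)}[q]$. Setting $q=1$ shows that $d$ divides $E(1)$. Hence $d^2$ divides $D(1)=A_d-A_{d/p}$.
\end{proof}

\section{Factorial ratios and the counting formulas}\label{sec:factorial}

Proposition~\ref{prop:recursion} can be written as
\begin{equation}\label{eq:Ad}
A_d=\frac{P(1)P(2)\cdots P(d)}{d!^c}.
\end{equation}
Since $A_d>0$, no positive integer is a root of $P$. By \eqref{eq:symmetry}, the polynomial $P$ has no integer root at all.

We write $(\alpha)_d=\alpha(\alpha+1)\cdots(\alpha+d-1)$, and $\{\alpha\}$ for the fractional part of $\alpha$. The letters $\mu$ and $\varphi$ denote the M\"obius and Euler functions.

\begin{lemma}\label{lem:rational}
The polynomial $P$ has degree $c$, and all its roots are rational.
\end{lemma}
\begin{proof}
Let $p$ be a prime large enough that $P$ is $p$-integral, its leading coefficient is a unit, and its distinct roots remain distinct modulo $p$. By Hensel's lemma, for every integer $j$,
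\[
v_p(P(j))=\sum_\rho v_p(j-\rho),
\]
where $\rho$ runs over the roots of $P$ in $\Z_p$, with multiplicity. Let $c_p$ be the number of these roots.

For $1\le j\le d$, the number $P(j)$ is nonzero, has bounded denominator, and has size $O(d^c)$. So each term on the right is $O(\log d)$. Counting the solutions of $j\equiv\rho$ modulo each power of $p$, we obtain from \eqref{eq:Ad}
\[
v_p(A_d)=\frac{c_p-c}{p-1}\,d+O(\log d).
\]
Since $A_d$ is an integer, $c_p\ge c\ge\deg P$. Thus $P$ has degree $c$ and splits over $\Q_p$ for all large $p$. By the Chebotarev density theorem, it splits over $\Q$.
\end{proof}

Write $P(x)=C\prod_{i=1}^c(x-1+\alpha_i)$, with $\alpha_i\in\Q\setminus\Z$. Then
\begin{equation}\label{eq:pochhammer}
A_d=C^d\prod_{i=1}^c\frac{(\alpha_i)_d}{d!}.
\end{equation}

\begin{lemma}\label{lem:galois}
The multiset of the $\alpha_i$ is a union of sets
\[
\Sigma_j=\{a/j:0<a<j,\ \gcd(a,j)=1\},\qquad j\ge2.
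\]
\end{lemma}
\begin{proof}
Let $M$ be a common denominator of the $\alpha_i$, and let $b$ be an integer prime to $M$. Fix $d\ge1$, and take a sufficiently large prime $p$ with $bp\equiv1\pmod M$.

Exactly one of the numbers $\alpha_i,\alpha_i+1,\dots,\alpha_i+p-1$ is divisible by $p$. Write it as $p\beta_i$. Then $\beta_i\in M^{-1}\Z$ and $\beta_i\equiv b\alpha_i\pmod\Z$. Moreover, $\beta_i$ is not an integer and lies within $O(1/p)$ of $[0,1]$. Hence $\beta_i=\{b\alpha_i\}$.

The factors of $(\alpha_i)_{pd}$ that are divisible by $p$ have product $p^d(\beta_i)_d$. By Wilson's theorem, the product of the other factors is congruent to $(-1)^d$. The same holds for $(pd)!$, with $1$ in place of $\beta_i$. Therefore
\[
A_{pd}\equiv C^d\prod_{i=1}^c\frac{(\beta_i)_d}{d!}\pmod p.
\]
Compare this with \eqref{eq:pochhammer}, using Corollary~\ref{cor:congruence}(1). The rational numbers $\prod_i(\alpha_i)_d$ and $\prod_i(\{b\alpha_i\})_d$ are congruent modulo infinitely many primes, so they are equal.

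This holds for all $d$, and hence $\prod_i(x+\alpha_i)=\prod_i(x+\{b\alpha_i\})$. The multiset of the $\alpha_i$ thus lies in $(0,1)$ and is invariant under all the maps $\alpha\mapsto\{b\alpha\}$. The orbits of these maps are the sets $\Sigma_j$.
\end{proof}

Let $m_j$ be the multiplicity of $\Sigma_j$, put $m_1=0$, and set
\[
b_w=\sum_{j:\,w\mid j}\mu(j/w)\,m_j.
\]
M\"obius inversion gives
\begin{equation}\label{eq:bw}
\sum_{w:\,j\mid w}b_w=m_j\quad(j\ge1),\qquad\sum_ww\,b_w=\sum_jm_j\varphi(j)=c.
\end{equation}

\begin{proposition}\label{prop:scale}
We have $C=\prod_ww^{wb_w}$, and $A_d=\prod_w\bigl((wd)!/d!^w\bigr)^{b_w}$ for all $d\ge0$.
\end{proposition}
\begin{proof}
Denote the last product by $B_d$, and put $\lambda=C\prod_ww^{-wb_w}$. The identity $(wd)!=w^{wd}\prod_{a=1}^w(a/w)_d$, together with \eqref{eq:pochhammer} and \eqref{eq:bw}, gives
\[
A_d=\lambda^dB_d.
\]
In particular, $\lambda$ is a positive rational number. We show that $\lambda=1$.

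Choose an odd prime $p$ such that $\lambda$ is a $p$-adic unit, $\kappa$ is $p$-integral, and $p>w$ whenever $b_w\ne0$. Let $d=p^k$. For $1\le a<p$,
\[
\binom{ad}d\Big/\binom{ad/p}{d/p}
=\prod_{\substack{0<j<d\\p\nmid j}}\Bigl(1+\frac{(a-1)d}j\Bigr)\equiv1\pmod{d^2},
\]
as one sees by pairing $j$ with $d-j$. Since $(wd)!/d!^w=\prod_{a=1}^w\binom{ad}d$, all the numbers $B_{p^k}$ are $p$-adic units, and $B_{p^k}\equiv B_{p^{k-1}}\pmod{p^{2k}}$. Corollary~\ref{cor:congruence}(2) now yields
\[
\lambda^{(p-1)p^{k-1}}\equiv1\pmod{p^{2k}}\qquad(k\ge1).
\]
If $\lambda\ne1$, then $v=v_p(\lambda^{p-1}-1)$ is a positive integer, and $\lambda^{(p-1)p^{k-1}}-1$ has valuation $v+k-1$. This is less than $2k$ for $k\ge v$. Hence $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \eqref{eq:standing}. By Proposition~\ref{prop:scale} and \eqref{eq:bw},
\[
a_d=\frac{\prod_w(wd)!^{\,b_w}}{d!^{\,n+1}}.
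\]
Let $\delta_1,\dots,\delta_k$ list each $w$ with $b_w>0$, repeated $b_w$ times. Let the $w_i$ consist of $n+1$ copies of $1$, together with each $w$ with $b_w<0$, repeated $-b_w$ times. Since $\sum_wb_w=m_1=0$, there are $n+k+1$ of them. This gives \eqref{eq:period}, and \eqref{eq:data} follows from \eqref{eq:bw}.

Finally, $(wd)!/(wd-w)!=d\,E_w(d,d-1)$. By Proposition~\ref{prop:recursion}, the two sides of \eqref{eq:lines} therefore agree at $(d,d-1)$ for every $d\ge1$. Both are homogeneous rational functions of degree $c$, so they are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
Again assume \eqref{eq:standing}. Let $W\subset H^*(X)$ be the span of the powers of $L$, so that $H^*(X)=W\oplus W^\perp$. The operator $\Lambda$ is self-adjoint with image in $W$, and hence vanishes on $W^\perp$. Thus $L*$ is nilpotent on $W^\perp$.

The vector $1$ is cyclic for $L*$ on $W$, and \eqref{eq:Lambda} gives
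\[
L^{*(n+1)}=F(1,1)\,L^{*c}=C\,L^{*c}.
\]
So the characteristic polynomial of $L*$ on $W$ is $x^c(x^r-C)$. Since $c_1(X)=rL$, Proposition~\ref{prop:scale} gives the asserted eigenvalues. It also gives
\[
C=\prod_{j\ge2}\Bigl(j\prod_{p\mid j}p^{1/(p-1)}\Bigr)^{m_j\varphi(j)}\ge4^c.
\]
Therefore $T\ge r\,4^{c/r}>r+c=n+1$.
\end{proof}

\end{document}
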